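\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\sB}{\mathcal B}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\can}{\mathrm{can}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\vphi}{\varphi}

\theoremstyle{plain}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{set}[subsection]{Setting}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
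\theoremstyle{remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\title[Limits of Ricci-flat metrics at a torus fibration]{Limits of Ricci-flat K\"ahler metrics\\ at a torus fibration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the limits of the Ricci-flat K\"ahler metrics on a Calabi--Yau variety when the K\"ahler class tends, in an arbitrary way, to the class of a torus fibration. Every limit is the sum of a Betti form and a current on the base which solves a Monge--Amp\`ere equation in a smaller cohomology class. For a Lagrangian fibration of a hyperk\"ahler manifold the limits are parametrized by a closed ball. For a projective hyperk\"ahler manifold with $b_2\ge5$ this yields all limits over the boundary of the ample cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

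On a compact K\"ahler manifold $X$ with $c_1(X)=0$, Yau's theorem \cite{Yau78} attaches a Ricci-flat metric $\omega_\beta$ to every K\"ahler class $\beta$. Tosatti \cite[Questions 1.3 and 1.5]{Tos25} asks whether $\beta\mapsto\omega_\beta$ extends continuously to the nef cone as a map to currents, how regular the limits are, and in which topology they are attained. The map does extend to nef and big classes, see \cite[Theorem 2.3]{Tos25}. Suppose instead that $\alpha$ is the pullback of a K\"ahler class by a fibration $f:X\to Y$. By work of Gross--Wilson, Song--Tian, Tosatti, Gross--Tosatti--Zhang and Hein--Tosatti \cite{GW00,ST12,Tos10,GTZ13,HT25}, along every ray $\alpha+t\lambda$ with $\lambda$ K\"ahler the metrics converge to the pullback of a canonical metric $\omega_\can$ on $Y$. However, Filip--Tosatti \cite{FT23} found an elliptic K3 surface on which another sequence of classes tending to $\alpha$ gives a different limit. To our knowledge, the set of all limits has not been determined, even for elliptic K3 surfaces.

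We treat arbitrary sequences when the general fiber of $f$ is a torus. For the first result $X$ may be singular, and $\omega_\beta$ then denotes the singular Ricci-flat metric of \cite{EGZ09}.

\begin{set}\label{setting}
Let $X$ be a compact K\"ahler variety of dimension $n$ with log terminal singularities and numerically trivial canonical class. Let $f:X\to Y$ be a surjective morphism with connected fibers onto a normal compact K\"ahler variety $(Y,\omega_Y)$ of dimension $m$, where $0<m<n$. Assume that there is a dense Zariski open set $Y^\circ\subset Y^{\rm reg}$ such that $X^\circ:=f^{-1}(Y^\circ)\to Y^\circ$ is a smooth family of complex tori. Put $k=n-m$ and $\alpha=f^*[\omega_Y]$, and fix a K\"ahler class $\lambda$ on $X$.

By blowing up outside $X^\circ$ and $Y^\circ$, choose a model $f':X'\to Y'$ of $f$ such that $X'$ and $Y'$ are compact K\"ahler manifolds and $\Sigma:=Y'\setminus Y^\circ$ is a divisor.
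\end{set}

The probability measure $\mu=\omega_\beta^n/\beta^n$ does not depend on $\beta$, and we put $\nu=f_*\mu$. For a smooth fiber $F$ we set
\[
v(\beta)=\int_F\beta^k,\qquad r(\beta)=\frac{\beta^n}{\binom nm\,v(\beta)}.
\]
By \cite[Theorem A]{BEGZ10}, a big class $\gamma\in H^{1,1}(Y',\R)$ contains a unique closed positive current $D_\gamma$ with $\langle D_\gamma^m\rangle=\vol(\gamma)\,\nu$. For $\gamma=[\omega_Y]$ this is $\omega_\can$.

Each K\"ahler class $\beta$ determines a \emph{semi-flat form} $\sigma(\beta)$ on $X^\circ$. It is closed, semipositive of rank $k$ and flat on the fibers, and it differs from $\omega_\beta$ by a $dd^c$-exact form and a form pulled back from $Y^\circ$. Restricting $\sigma(\beta)$ to the kernel of $\sigma(\lambda)$ gives a closed semipositive form $\Theta(\beta)$ on $Y^\circ$, the \emph{Betti form} of $\beta$; see Definition~\ref{def forms}. We will show that the Betti forms span a finite-dimensional vector space $\sB$ and that their extensions by zero are closed currents on $Y'$.

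\begin{bigthm}\label{thm A}
In Setting~\ref{setting}, let $\beta_i$ be any sequence of K\"ahler classes converging to $\alpha$. Then the sequence $\Theta(\beta_i)$ is bounded in $\sB$. Suppose that it converges to $\Theta$, and put $\gamma=[\omega_Y]-[\Theta]\in H^{1,1}(Y',\R)$. Then the following hold.
\begin{enumerate}
\item The class $\gamma$ is pseudoeffective and $r(\beta_i)\to\vol(\gamma)$.
\item Every weak cluster value of $(\omega_{\beta_i})$ on $X'$ has the form $f'^*(\Theta+D)$, where $D\in\gamma$ is a closed positive current with $\langle D^m\rangle=\vol(\gamma)\,\nu$.
\item If $\gamma$ is big, then $\omega_{\beta_i}\to f'^*(\Theta+D_\gamma)$ weakly on $X'$.
\end{enumerate}
\end{bigthm}

Along a ray one has $\Theta=0$, and the limit found in \cite{Tos10} is recovered. In general the limit splits into two closed positive currents. Bakker--Guenancia--Lehn \cite[Section 6]{BGL22} obtain a splitting of this kind for a limit of Ricci-flat metrics with varying complex structure, and there the two summands come from two factors. Here both summands live on the base, and they play different roles: only $D_\gamma$ is seen by the Riemannian distance.

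\begin{bigthm}\label{thm B}
In Theorem~\ref{thm A}, assume that $X$ is smooth and $\gamma$ is big. Let $U\subset Y^\circ$ be an open subset of the ample locus of $\gamma$ on which $D_\gamma$ is smooth. Then
\[
\omega_{\beta_i}\longrightarrow f^*(\Theta+D_\gamma)\quad\text{in }C^\infty_{\rm loc}(f^{-1}(U)).
\]
Moreover, on compact subsets of $f^{-1}(U)$ the curvature of $\omega_{\beta_i}$ is uniformly bounded, and the $\omega_{\beta_i}$-norm of $\omega_{\beta_i}-\sigma(\beta_i)-f^*D_\gamma$ tends uniformly to zero.
\end{bigthm}

For hyperk\"ahler manifolds the answer is complete and explicit. Let $X$ be an irreducible holomorphic symplectic manifold of dimension $2m$ with Beauville--Bogomolov form $q$. Let $f:X\to Y$ be a Lagrangian fibration onto a normal projective variety, and let $[\omega_Y]$ be an integral ample class. On the orthogonal complement $W$ of $\alpha$ and $\lambda$ in $H^{1,1}(X,\R)$, the form $|w|^2:=-q(w)$ is positive definite. Write a K\"ahler class as $\beta=a\alpha+t\lambda+w$ with $w\in W$, and put
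\[
b(\beta)=\frac{w}{\sqrt{2q(\alpha,\beta)}}.
\]
It turns out that $\Theta(\beta)=\Theta_{b(\beta)}$, where $b\mapsto\Theta_b$ is a quadratic map from $W$ to semipositive forms on $Y^\circ$; see \eqref{eq theta b}. Let $W_0\subset W$ be the subspace of classes of degree zero on every curve contracted by $f$.

\begin{bigthm}\label{thm C}
Let $f:X\to Y$ be a Lagrangian fibration as above.
\begin{enumerate}
\item The cluster values of $b(\beta)$, as the K\"ahler class $\beta$ tends to $\alpha$, form the closed unit ball of $W_0$.
\item If $\beta_i\to\alpha$ and $b(\beta_i)\to b$, then
\[
\omega_{\beta_i}\longrightarrow(1-|b|^2)\,f^*\omega_\can+f^*\Theta_b
\]
weakly on $X$, where $f^*\Theta_b$ is extended by zero from $X^\circ$.
\item If $|b|<1$, the convergence holds in $C^\infty_{\rm loc}(X^\circ)$.
\end{enumerate}
\end{bigthm}

In particular every limit is smooth on $X^\circ$. Rays give the center of the ball. The second sequence of Filip--Tosatti, which comes from iterating a parabolic automorphism, gives a point of the boundary sphere. There smooth convergence can fail, by an observation of Cao reported in \cite[\S3.1]{Tos25}, so the condition in (3) cannot be dropped. Theorem~\ref{thm C} also shows that the discontinuity found in \cite{FT23} occurs for every elliptic K3 surface whose fibers do not have too many components, see Corollary~\ref{cor discontinuous}.

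Combined with known results, Theorem~\ref{thm C} accounts for the whole boundary of the ample cone.

\begin{bigcor}\label{cor D}
Let $X$ be a projective irreducible holomorphic symplectic manifold with $b_2(X)\ge5$, and let $\beta_i\in N^1(X)_\R$ be ample classes converging to $\alpha\ne0$. If $\R\alpha$ is not a rational isotropic line, then $\omega_{\beta_i}$ converges weakly to a current which depends only on $\alpha$. Otherwise the possible limits are, up to scaling, those of Theorem~\ref{thm C}.
\end{bigcor}

The last assertion uses that rational isotropic nef classes are semiample. This is classical for K3 surfaces; in general we quote the preprint \cite{OAI26}. Nothing else in the paper depends on that preprint.

The usual estimates along rays compare $\omega_\beta$ with the reference metric $f^*\omega_Y+t\omega_\lambda$. For a general sequence the class $\beta_i-\alpha$ has no positivity, and it can be much larger than its restriction to a fiber, so no such reference metric is at hand. We replace these estimates by two opposite inequalities. The first comes from averaging $\omega_\beta$ over fiberwise translations. The average has the form $\sigma(\beta)+f^*\eta_\beta$, and concavity of the determinant gives $\eta_\beta^m\ge r(\beta)\nu$ with no error term. For the second, we turn any K\"ahler current in $\gamma$ into positive currents in the classes $\beta_i$, which gives $\vol(\gamma)\le\liminf r(\beta_i)$. Together they force the Monge--Amp\`ere equation in the limit.

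The second inequality requires the semi-flat forms to extend across the singular fibers. For transcendental classes and fibrations without a section, we deduce this from the compactness of the components of the Douady space and a version of Tate's construction of canonical heights.

Several ingredients are borrowed. Semi-flat forms, and the translation needed to compare them with $\omega_\beta$, appear in \cite{GW00,GTZ13}. Betti forms as boundary currents, and the idea of blowing up the rational points of the boundary, are due to Filip--Tosatti \cite{FT23} for K3 surfaces. Averaging over the collapsing torus goes back to \cite{CFG92}, and the use of Savin's theorem for collapsing Calabi--Yau metrics is due to Y.~Li \cite{Li22}.

These results fall short of a full answer to Tosatti's questions, and they are narrower in scope than the decomposition theorem of \cite{BGL22}. We do not treat fibers other than tori. When $\gamma$ is not big, Theorem~\ref{thm A} does not in general identify $D$. The convergence along rays for an arbitrary nef class \cite[Question 3.2]{Tos25} is not addressed.

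\subsection{Outline}
\begin{itemize}
\item Section~\ref{sec semiflat}. We define the semi-flat and Betti forms and prove the first inequality.
\item Section~\ref{sec extension}. We extend these forms across the singular fibers and compute their classes.
\item Section~\ref{sec splitting}. We prove the second inequality and Theorem~\ref{thm A}.
\item Section~\ref{sec smooth}. We improve weak convergence to smooth convergence, proving Theorem~\ref{thm B}.
\item Section~\ref{sec lagrangian}. We specialize to Lagrangian fibrations and prove Theorem~\ref{thm C} and Corollary~\ref{cor D}.
\end{itemize}

\subsection*{Notation and Conventions}
We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. For singular $X$, we denote by $H^{1,1}(X)$ the finite-dimensional space of classes of real $(1,1)$-forms with local potentials, see \cite[Section 6]{BGL22}. It is spanned by the K\"ahler classes. The current $\omega_\beta$ has bounded potentials and is a smooth Ricci-flat metric on $X^{\rm reg}$ \cite{EGZ09,Pau08}. Forms, currents and classes on $X$ or $Y$ keep their names when pulled back to $X'$ or $Y'$. We write $D_\ac$ for the absolutely continuous part of a current $D$, and $\langle D^m\rangle$ for its non-pluripolar product.

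\section{Semi-flat forms on torus fibrations}\label{sec semiflat}

Until the end of Section~\ref{sec smooth} we work in Setting~\ref{setting}. We choose smooth representatives $\theta_\beta$ of the classes $\beta\in H^{1,1}(X)$, depending linearly on $\beta$, with $\theta_\alpha=f^*\omega_Y$.

\subsection{Averaging}
Let $V=f_*T_{X^\circ/Y^\circ}$ and let $\Lambda\subset V$ be the local system of period lattices. Its local sections are holomorphic, and hence so are those of $\Lambda_\R=\Lambda\otimes\R$. Over a simply connected open set $U\subset Y^\circ$, the compact real torus $\T=\Lambda_\R/\Lambda$ therefore acts on $f^{-1}(U)$ by biholomorphisms, simply transitively on each fiber. Averaging over $\T$ defines an operator $A$ on forms and currents on all of $X^\circ$. It is weakly continuous, commutes with $\partial$ and $\bar\partial$, and preserves positivity. We call a form \emph{invariant} if it is fixed by $A$.

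\begin{lemma}\label{lem average}
\begin{enumerate}
\item The volume form $\mu$ is invariant.
\item For every smooth closed real $(1,1)$-form $\theta$ on $X^\circ$ there is a unique smooth function $u_\theta$ such that $A\theta=\theta+dd^cu_\theta$ and $Au_\theta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in\T$. Both $\mu$ and $g^*\mu$ are volume forms of Ricci-flat K\"ahler metrics, so $\log(g^*\mu/\mu)$ is pluriharmonic and thus constant on the fibers. It vanishes because $f_*g^*\mu=f_*\mu$.

For (2), the $\partial\bar\partial$-lemma on the fibers gives a unique smooth $u$ with $Au=0$ such that $\chi:=\theta+dd^cu-A\theta$ restricts to zero on each fiber. The form $\chi$ is closed and $A\chi=0$. Let $\xi$ be an invariant $(1,0)$-lift of a local vector field on $Y^\circ$. The flows of the real and imaginary parts of $\xi$ permute the fibers, so $d\iota_\xi\chi=L_\xi\chi$ restricts to zero on each fiber $F$. Hence $\iota_\xi\chi|_F$ is a closed $(0,1)$-form on a torus. Such a form is translation invariant, so it equals its average, which is zero. Thus $\chi$ is killed by all vertical vectors. Being closed, it is a pullback from $Y^\circ$, and so $\chi=A\chi=0$.
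\end{proof}

\begin{lemma}\label{lem schur}
Let $\theta$ be an invariant closed real $(1,1)$-form which is positive definite on the fibers. There is a unique decomposition $\theta=\sigma+f^*\eta$ with $\sigma$ semipositive of rank $k$. Both summands are closed and invariant, and
\begin{equation}\label{eq schur}
f_*\theta^{k+1}=(k+1)\Big(\int_F\theta^k\Big)\,\eta .
\end{equation}
\end{lemma}

\begin{proof}
Let $H$ be the $\theta$-orthogonal complement of the vertical tangent bundle. The form $\sigma$ must agree with $\theta$ on vertical vectors and have kernel $H$, and this defines it. Then $\theta-\sigma$ is invariant and killed by vertical vectors, so it is a pullback $f^*\eta$. In $(\sigma+f^*\eta)^{k+1}$ only the term $(k+1)\sigma^k\wedge f^*\eta$ has nonzero fiber integral. This gives \eqref{eq schur}, which shows that $\eta$ is closed.
\end{proof}

Adding a pullback to $\theta$ does not change $\sigma$. Two smooth forms on $X^\circ$ which differ by $dd^c\vphi$ have averages which differ by the pullback $dd^cA\vphi$. We may therefore use $\omega_\beta$ in place of $\theta_\beta$ in the first part of the following definition.

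\begin{definition}\label{def forms}
For a K\"ahler class $\beta$, the \emph{semi-flat form} $\sigma(\beta)$ is the rank $k$ summand of $A\theta_\beta$ given by Lemma~\ref{lem schur}. The \emph{Betti form} is
\[
\Theta(\beta)=v(\lambda)^{-1}f_*\big(\sigma(\beta)\wedge\sigma(\lambda)^k\big)\ge0 .
\]
For any $\beta\in H^{1,1}(X)$ we put
\[
h(\beta)=v(\lambda)^{-1}f_*\big(A\theta_\beta\wedge\sigma(\lambda)^k\big),\qquad L(\beta)=A\theta_\beta-f^*h(\beta).
\]
\end{definition}

All these forms are closed. The maps $h$ and $L$ are linear, with $h(\alpha)=\omega_Y$, $L(\alpha)=0$ and $L(\lambda)=\sigma(\lambda)$. The restriction of $L(\beta)$ to $\ker\sigma(\lambda)$ is zero. For K\"ahler $\beta$ the difference $\sigma(\beta)-L(\beta)$ is a pullback, so
\begin{equation}\label{eq sigma}
\sigma(\beta)=L(\beta)+f^*\Theta(\beta).
\end{equation}

\begin{lemma}\label{lem finite}
The span $\sB$ of the forms $\Theta(\beta)$ is finite-dimensional.
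\end{lemma}

\begin{proof}
By \eqref{eq sigma} and \eqref{eq schur} we have $(k+1)v(\beta)\Theta(\beta)=-f_*L(\beta)^{k+1}$. Hence $\sB$ lies in the image of a linear map defined on $\operatorname{Sym}^{k+1}H^{1,1}(X)$.
\end{proof}

We can now prove the first inequality.

\begin{proposition}\label{prop first}
For every K\"ahler class $\beta$ we have $A\omega_\beta=\sigma(\beta)+f^*\eta_\beta$, where $\eta_\beta$ is a K\"ahler form on $Y^\circ$ with
\[
\eta_\beta^m\ge r(\beta)\,\nu .
\]
\end{proposition}

\begin{proof}
The decomposition is that of Lemma~\ref{lem schur}, and $\eta_\beta>0$ since $A\omega_\beta>0$. By Lemma~\ref{lem average}, all translates $g^*\omega_\beta$ have the same volume form $\beta^n\mu$. As $\det^{1/n}$ is concave on positive hermitian matrices, we get
\[
\binom nm\,\sigma(\beta)^k\wedge f^*\eta_\beta^m=(A\omega_\beta)^n\ge\beta^n\mu .
\]
It remains to integrate over the fibers.
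\end{proof}

\section{Extension across the singular fibers}\label{sec extension}

In this section we show that the forms of Definition~\ref{def forms} have finite mass. We need two preliminary facts.

\begin{lemma}\label{lem classes}
Let $g:M\to N$ be a surjective morphism of compact K\"ahler manifolds which is smooth over the complement $N^\circ$ of a divisor, and put $M^\circ=g^{-1}(N^\circ)$. Let $\xi\in H^{1,1}(M,\R)$ be a class whose restriction to $M^\circ$ lies in $g^*H^2(N^\circ,\R)$. Then $\xi=g^*\zeta+[E]$ for some $\zeta\in H^{1,1}(N,\R)$ and some $\R$-divisor $E$ supported on $M\setminus M^\circ$.
\end{lemma}

\begin{proof}
Let $d$ be the relative dimension, let $\kappa$ be a K\"ahler class on $M$, and let $c$ be the integral of $\kappa^d$ over a smooth fiber. Put $\zeta=c^{-1}g_*(\xi\cup\kappa^d)$. By the projection formula, $\xi-g^*\zeta$ restricts to zero on $M^\circ$. The kernel of $H^2(M,\R)\to H^2(M^\circ,\R)$ is spanned by the components of $M\setminus M^\circ$.
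\end{proof}

Let $P^\circ=X^\circ\times_{Y^\circ}X^\circ$. Through the first projection it is a family of tori over $X^\circ$, with the diagonal as zero section. Multiplication by $j$ is given by $[j](x,x')=(x,e_j(x,x'))$, where
\[
e_j(x,x')=x+j(x'-x).
\]

\begin{lemma}\label{lem meromorphic}
The map $[2]$ is meromorphic on the closure of $P^\circ$ in $X'\times X'$.
\end{lemma}

\begin{proof}
We must show that the graph $G\subset(X^\circ)^3$ of $e_2$ has analytic closure in $(X')^3$. The fiber $G_y$ of $G$ over $y\in Y^\circ$ is a translate of a subtorus of $F_y^3$, where $F_y=f'^{-1}(y)$. Let $\mathcal D$ be the Douady space of $(X')^3$. Let $\sZ\subset\mathcal D\times X'$ be the closed analytic set of pairs $(Z,x)$ with
\[
(x,x,x)\in Z\subset F_{f'(x)}^3 .
\]
The map $s(x)=(G_{f(x)},x)$ is a holomorphic section of $\sZ\to X'$ over $X^\circ$.

The image of $s$ is open in $\sZ$. Indeed, if $(Z,x)$ is close to a point of the image, then $Z$ is a small deformation of a torus and hence a torus. Its embedding in $F_{f(x)}^3$ is affine and has the same image in first homology as that of $G_{f(x)}$. Since both contain $(x,x,x)$, they coincide.

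Let $\sZ_1$ be the irreducible component of $\sZ$ containing $s(X^\circ)$. Its part over $X^\circ$ is connected and contains $s(X^\circ)$ as an open and closed subset, so it equals $s(X^\circ)$. The irreducible components of $\mathcal D$ are compact by \cite{Fuj78}, so $\sZ_1$ is compact. The union of the subspaces $Z$ parametrized by $\sZ_1$ is thus a compact analytic subset of $(X')^3$ which meets $(X^\circ)^3$ exactly in $G$.
\end{proof}

\begin{proposition}\label{prop mass}
For every K\"ahler class $\beta$, the forms $\sigma(\beta)$ and $\Theta(\beta)$ have finite mass on $X'$ and $Y'$ respectively.
\end{proposition}

\begin{proof}
Let $\theta\in\beta$ be a K\"ahler form on $X$ and put $u=u_\theta$. Let $s_\Sigma$ be a section defining $\Sigma$, with a hermitian norm satisfying $|s_\Sigma|\le1/2$. We first show that
\begin{equation}\label{eq osc}
\osc_{F_y}u\le-C\log|s_\Sigma(y)|\qquad\text{for all }y\in Y^\circ .
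\end{equation}

By Lemma~\ref{lem meromorphic}, there is a compact K\"ahler manifold $P'\supset P^\circ$ on which the first projection $p$ and the maps $e_1,e_2,e_4$ extend to morphisms to $X'$, and such that $P'\setminus P^\circ$ is the preimage of $\Sigma$. Consider the smooth form
\[
\xi=e_4^*\theta-6e_2^*\theta+8e_1^*\theta
\]
on $P'$. On $P^\circ$ it equals $([2]^*-4)([2]^*-2)e_1^*\theta$. The operator $[2]^*$ acts on $R^jp_*\R$ by $2^j$, and so it acts on the graded pieces of the Leray filtration of $H^2(P^\circ,\R)$ by $4$, $2$ and $1$. Therefore the class of $\xi$ on $P^\circ$ lies in $p^*H^2(X^\circ,\R)$. By Lemma~\ref{lem classes} and the $\partial\bar\partial$-lemma,
\[
\xi=p^*\zeta+[E]+dd^cg,
\]
where $\zeta$ is a smooth form on $X'$ and $E$ is supported on $P'\setminus P^\circ$. By the Poincar\'e--Lelong formula, $g$ is smooth on $P^\circ$ and has at most logarithmic singularities along $E$. Thus $|g|\le-C\log|s_\Sigma(y)|$ at points over $y$.

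Now restrict to the fiber $\{x\}\times F_y$, and take $x$ as the origin of $F_y$. On this fiber $\theta=A\theta-dd^cu$. The flat form $A\theta$ contributes $(16-24+8)A\theta=0$ to $\xi$. Hence
\[
g(x,z)=-u(4z)+6u(2z)-8u(z)+\text{const}.
\]
It follows that $8\osc u\le\osc g+7\osc u$ on $F_y$, which proves \eqref{eq osc}.

Since $Au=0$, the function $u+C\log|s_\Sigma\circ f'|$ is bounded above on $X^\circ$. As $\theta+dd^cu\ge0$, it is plurisubharmonic with respect to a smooth form on $X'$, so it extends to a quasi-plurisubharmonic function on $X'$. Thus $A\theta=\theta+dd^cu$ has finite mass, and so does $\sigma(\beta)\le A\theta$.

By the Skoda--El Mir theorem, $\sigma(\beta)$ and $\sigma(\lambda)$ extend by zero to closed positive currents on $X'$. For a K\"ahler form $\omega'$ on $Y'$ we have
\[
v(\lambda)\int_{Y^\circ}\Theta(\beta)\wedge\omega'^{\,m-1}=\int_{X^\circ}\sigma(\beta)\wedge\sigma(\lambda)^k\wedge f^*\omega'^{\,m-1}.
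\]
This is finite, because non-pluripolar products on a compact K\"ahler manifold have finite mass \cite[Proposition 1.6]{BEGZ10}.
\end{proof}

From now on, elements of $\sB$ are extended by zero to closed currents on $Y'$. For K\"ahler $\beta$, equation \eqref{eq sigma} writes $L(\beta)$ as a difference of closed positive forms of finite mass on $X^\circ$. By linearity, every $L(\beta)$ extends by zero to a closed current on $X'$, again denoted by $L(\beta)$. For K\"ahler $\beta$ we have
\begin{equation}\label{eq positive}
L(\beta)+f'^*\Theta(\beta)\ge0\quad\text{on }X'.
\end{equation}
Indeed, this current equals $\sigma(\beta)$ on $X^\circ$, and only the positive current $f'^*\Theta(\beta)$ can charge the complement.

\begin{corollary}\label{cor class}
There are linear maps $\zeta$ and $E$, from $H^{1,1}(X)$ to $H^{1,1}(Y',\R)$ and to the space of $\R$-divisors supported on $X'\setminus X^\circ$ respectively, such that
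\[
\beta=[L(\beta)]+f'^*\zeta(\beta)+[E(\beta)]\quad\text{in }H^{1,1}(X',\R),
\]
and such that $\zeta(\alpha)=[\omega_Y]$ and $E(\alpha)=0$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem average}, the class $\beta-[L(\beta)]$ restricts to $f^*[h(\beta)]$ on $X^\circ$. Complete $\alpha$ to a basis of $H^{1,1}(X)$ and apply Lemma~\ref{lem classes} to the other basis vectors.
\end{proof}

\section{Splittings of limit currents}\label{sec splitting}

\subsection{Reminder on volumes}\label{sec volumes}
We use the following facts from \cite{Bou02} and \cite[Section 1]{BEGZ10}. Let $\gamma$ be a pseudoeffective class on a compact K\"ahler manifold of dimension $d$. Its volume is
\[
\vol(\gamma)=\sup_D\int D_\ac^d,
\]
where $D$ ranges over the closed positive currents in $\gamma$. It equals $\gamma^d$ if $\gamma$ is nef. It is positive exactly when $\gamma$ is big, that is, when $\gamma$ contains a K\"ahler current. In that case the supremum may be taken over K\"ahler currents. Finally, $\int\langle D^d\rangle\le\vol(\gamma)$ for every closed positive $D\in\gamma$.

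\begin{lemma}\label{lem limit}
Let $\eta_i$ be K\"ahler forms on $Y^\circ$ which converge weakly to a current $D$ and satisfy $\eta_i^m\ge r_i\nu$ with $r_i\ge0$. Then $r:=\limsup r_i$ is finite and $\langle D^m\rangle\ge r\nu$.
\end{lemma}

\begin{proof}
In local coordinates the hypothesis reads $\det\eta_i\ge r_ig$ for a smooth function $g>0$. For every constant positive hermitian matrix $H$ of determinant one, we get $\tr_H\eta_i\ge m(r_ig)^{1/m}$. Hence $r<\infty$, and a local potential $\psi$ of $D$ satisfies
\[
\tr_Hdd^c\psi\ge m(rg)^{1/m}.
\]
Let $\chi$ be a smooth convex function with $0\le\chi'\le1$. Regularizing $\psi$ by convolution gives $\tr_Hdd^c\chi(\psi)\ge m\chi'(\psi)(rg)^{1/m}$. Passing to the limit, the function $\psi_j=\max(\psi,-j)$ satisfies $\tr_Hdd^c\psi_j\ge mG_j$, where $G_j=\mathbf 1_{\{\psi>-j\}}(rg)^{1/m}$.

Convolve with a smoothing kernel $\rho_\epsilon$ and minimize over $H$. This gives
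\[
\det dd^c(\psi_j*\rho_\epsilon)\ge(G_j*\rho_\epsilon)^m .
\]
The Monge--Amp\`ere operator is continuous along decreasing sequences with locally bounded limit, so $(dd^c\psi_j)^m\ge\mathbf 1_{\{\psi>-j\}}\,r\nu$. We conclude by letting $j\to\infty$.
\end{proof}

The next proposition contains the second inequality.

\begin{proposition}\label{prop test}
Let $\beta_i\to\alpha$ be K\"ahler classes with $\Theta(\beta_i)\to\Theta$, and let $D'$ be a K\"ahler current in $\gamma=[\omega_Y]-[\Theta]$. For large $i$ there are closed positive currents $R_i\in\beta_i$ on $X'$, and smooth forms $\rho_i$ on $Y'$ tending to zero in $C^\infty$, such that
\begin{enumerate}
\item $R_i=\sigma(\beta_i)+f^*(D'+\rho_i)$ on $X^\circ$;
\item $R_i\to f'^*(\Theta+D')$ weakly on $X'$.
\end{enumerate}
Consequently, if $\gamma$ is big, then $\vol(\gamma)\le\liminf r(\beta_i)$.
\end{proposition}

\begin{proof}
We use the notation of Corollary~\ref{cor class}. Since $E(\beta_i)\to0$, there are $\epsilon_i\to0$ such that $E_i:=E(\beta_i)+\epsilon_if'^*\Sigma$ is effective. The classes
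\[
\zeta(\beta_i)-[\Theta(\beta_i)]-\epsilon_i[\Sigma]-\gamma
\]
tend to zero. Let $\rho_i$ be their harmonic representatives for a fixed K\"ahler metric on $Y'$, and set
\[
R_i=\big(L(\beta_i)+f'^*\Theta(\beta_i)\big)+f'^*(D'+\rho_i)+[E_i].
\]
This current lies in $\beta_i$ by Corollary~\ref{cor class}. The first term is positive by \eqref{eq positive}, and the second is positive for large $i$ because $D'$ is a K\"ahler current. Property (1) follows from \eqref{eq sigma}. Property (2) holds because $L(\beta_i)\to L(\alpha)=0$ and $\Theta(\beta_i)\to\Theta$ in finite-dimensional spaces of currents.

Since $\beta_i$ is nef on $X'$, we obtain
\[
\beta_i^n\ge\int_{X^\circ}(R_i)_\ac^n=\binom nm v(\beta_i)\int_{Y^\circ}(D'_\ac+\rho_i)^m .
\]
Fatou's lemma gives $\liminf r(\beta_i)\ge\int(D'_\ac)^m$, and we take the supremum over $D'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm A}}
The currents $\omega_{\beta_i}$ have bounded mass on $X'$. Consider a subsequence along which they converge to a current $T\in\alpha$. The potential of $T$ with respect to $f'^*\omega_Y$ is constant on the fibers of $f'$, which are compact and connected. Hence $T=f'^*S$ for a closed positive current $S\in[\omega_Y]$ on $Y'$. On $X^\circ$ we have $A\omega_{\beta_i}\to AT=T$ and $L(\beta_i)\to0$. By Proposition~\ref{prop first} and \eqref{eq sigma},
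\begin{equation}\label{eq sum}
\Theta(\beta_i)+\eta_{\beta_i}\longrightarrow S\quad\text{weakly on }Y^\circ .
\end{equation}
Both summands are positive, so the forms $\Theta(\beta_i)$ have locally bounded mass along this subsequence. By Lemma~\ref{lem finite} they are bounded in $\sB$. Every subsequence has a further subsequence of this kind, so the whole sequence $\Theta(\beta_i)$ is bounded.

Now assume that $\Theta(\beta_i)\to\Theta$, and put $D=S-\Theta\in\gamma$. By \eqref{eq sum}, $D$ is the limit of $\eta_{\beta_i}$ on $Y^\circ$ along our subsequence. As $\Theta$ does not charge $\Sigma$, the current $D$ is positive on $Y'$. In particular $\gamma$ is pseudoeffective. Let $r=\limsup r(\beta_i)$ along the subsequence. Proposition~\ref{prop first} and Lemma~\ref{lem limit} give $\langle D^m\rangle\ge r\nu$. Since $\nu$ is a probability measure on $Y^\circ$, we get
\[
r\le\int\langle D^m\rangle\le\vol(\gamma)\le\liminf r(\beta_i).
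\]
The last inequality is Proposition~\ref{prop test} if $\gamma$ is big, and is trivial otherwise. Thus equality holds throughout and $\langle D^m\rangle=\vol(\gamma)\nu$. The subsequence was arbitrary, so (1) and (2) follow. If $\gamma$ is big, then $D=D_\gamma$ by uniqueness, and (3) follows. \qed

\section{Smooth convergence}\label{sec smooth}

In this section $X$ is smooth. By \cite[Theorem 3.1]{Tos09}, the diameter of $\omega_\beta$ is bounded when $\beta$ ranges over a bounded set of K\"ahler classes. We also need the following standard estimates.

\begin{lemma}\label{lem heat}
Suppose that $\omega_\beta$ has diameter at most $d$, and let $\psi$ be $\omega_\beta$-plurisubharmonic. There is a constant $C$ depending only on $n$ such that
\begin{enumerate}
\item $\sup\psi\le\int\psi\,d\mu+Cd^2$;
\item $\sup\psi\le C\big(s+(d^2/s)^n\|\psi\|_{L^1(\mu)}\big)$ for $0<s\le d^2$.
\end{enumerate}
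\end{lemma}

\begin{proof}
We have $\Delta\psi\ge-C$. The first estimate follows from the lower bound $-Cd^2$ for the Green function relative to $\mu$, see \cite[Theorem 3.2]{BM87}. For the second, note that $\psi\le e^{s\Delta}\psi+Cs$. The heat kernel relative to $\mu$ is at most $C(d^2/s)^n$, by \cite{LY86} and volume comparison.
\end{proof}

\subsection{Proof of Theorem \ref{thm B}}
We write $D=D_\gamma$, $\omega_i=\omega_{\beta_i}$, $\sigma_i=\sigma(\beta_i)$ and $\theta_i=\theta_{\beta_i}$. All global potentials are normalized to have zero mean with respect to $\mu$. Write $\omega_i=\theta_i+dd^c\vphi_i$ and $f'^*(\Theta+D)=\theta_\alpha+dd^c\vphi$. By Theorem~\ref{thm A} we have $\vphi_i\to\vphi$ in $L^1$, and $\vphi$ is smooth on $f^{-1}(U)$.

\begin{step}
We have $\vphi_i\to\vphi$ locally uniformly on $f^{-1}(U)$.
\end{step}

Let $K\subset f^{-1}(U)$ be compact. Hartogs' lemma gives $\limsup\sup_K(\vphi_i-\vphi)\le0$.

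For the lower bound, choose a K\"ahler current $D_+\in\gamma$ which is smooth on the ample locus \cite[Theorem 3.17]{Bou04}, and write $f'^*(\Theta+D_+)=\theta_\alpha+dd^c\vphi_+$. For small $\delta>0$, apply Proposition~\ref{prop test} to $D'=(1-\delta)D+\delta D_+$, and write $R_i=\theta_i+dd^c\chi_i$. The functions $\chi_i$ descend to $\theta_i$-plurisubharmonic functions on $X$, and they converge to $(1-\delta)\vphi+\delta\vphi_+$ in $L^1$. On $f^{-1}(U)$ the forms $R_i$ converge locally smoothly, so by elliptic regularity the $\chi_i$ converge uniformly on $K$.

The function $\chi_i-\vphi_i$ is $\omega_i$-plurisubharmonic, and its $L^1$-norm is at most $C\delta$ for large $i$. Lemma~\ref{lem heat}(2) with $s=\delta^{1/(n+1)}$ gives $\chi_i-\vphi_i\le C\delta^{1/(n+1)}$. Therefore
\[
\liminf\,\inf_K(\vphi_i-\vphi)\ge-\delta\sup_K|\vphi_+-\vphi|-C\delta^{1/(n+1)},
\]
and we let $\delta\to0$.

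\begin{step}
Comparison with an exact semi-flat solution.
\end{step}

Put $c_i=(r(\beta_i)/\vol(\gamma))^{1/m}$, which tends to $1$, and let $\widehat\omega_i=\sigma_i+c_if^*D$ on $f^{-1}(U)$. The invariant volume forms $\sigma_i^k\wedge f^*\nu$ and $v(\beta_i)\mu$ have the same direct image, so they are equal. Hence
\[
\widehat\omega_i^n=\binom nm r(\beta_i)\,\sigma_i^k\wedge f^*\nu=\beta_i^n\mu=\omega_i^n .
\]
By Lemma~\ref{lem average} and \eqref{eq sigma},
\[
\omega_i-\widehat\omega_i=dd^c(\vphi_i-\vphi-u_{\theta_i})+f^*\big(h(\beta_i)-\omega_Y+\Theta-\Theta(\beta_i)+(1-c_i)D\big).
\]
By linearity, $u_{\theta_i}\to u_{\theta_\alpha}=0$ locally smoothly. The closed form in the last bracket also tends to zero locally smoothly. Over a small coordinate ball $B\Subset U$ we can therefore write
\begin{equation}\label{eq perturb}
\omega_i=\widehat\omega_i+dd^cw_i,\qquad(\widehat\omega_i+dd^cw_i)^n=\widehat\omega_i^n,\qquad\sup|w_i|\to0 .
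\end{equation}

\begin{step}
Choice of coordinates.
\end{step}

It suffices to prove the assertions at the points of an arbitrary convergent sequence $x_i$ in $f^{-1}(B)$, after passing to a subsequence. Put $y_i=f(x_i)$.

The form $\sigma_i$ is closed and of constant rank, so its kernel is a foliation with complex leaves transverse to the fibers. The leaf through $x_i$ is a holomorphic section $s_i$ over $B$, and the other leaves are its translates under $\T$. In the trivialization $\T\times B\to f^{-1}(B)$ defined by $s_i$, the form $\sigma_i$ is thus a constant symplectic form on $\Lambda_\R$. It is compatible with the complex structure of every fiber.

Choose a symplectic basis $e_1,\dots,e_k,e_1',\dots,e_k'$ of $\Lambda_\R$ with $e'_j=\sqrt{-1}\,e_j$ in $V_{y_i}$. The $e_j$ form a holomorphic frame of $V|_B$. We have $e'=\tau_ie$ for a holomorphic map $\tau_i$ from $B$ to the Siegel upper half space, with $\tau_i(y_i)=\sqrt{-1}\,I$. Consider the holomorphic covering
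\[
\pi_i:B\times\C^k\to f^{-1}(B),\qquad\pi_i(y,z)=s_i(y)+\textstyle\sum_jz_je_j .
\]
If we write $z=a+\tau_i(y)a'$ with $a,a'\in\R^k$, then $\pi_i^*\sigma_i=\sum_jda_j\wedge da'_j$. By the Schwarz lemma, a subsequence of the $\tau_i$ converges locally uniformly to a map into the Siegel upper half space. Hence $\pi_i^*\widehat\omega_i$ converges locally smoothly to a K\"ahler form on $B\times\C^k$.

\begin{step}
End of the proof.
\end{step}

We use Savin's theorem \cite[Theorem 1.1]{Sav07}. Let $G(D^2w,x)=0$ be a degenerate elliptic equation on a ball, with $G(0,x)=0$, such that $G$ is smooth and uniformly elliptic near $D^2w=0$. The theorem says that for any $\epsilon>0$, a solution of sufficiently small supremum norm has $C^{2,1/2}$-norm at most $\epsilon$ on the ball of half the radius. The required smallness depends only on $\epsilon$, the dimension and the bounds on $G$ near $D^2w=0$.

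Apply this to the pullback of \eqref{eq perturb} by $\pi_i$, on a ball of fixed radius around $(y_i,0)$. Here the determinant is extended by zero to matrices which are not semipositive, so that the equation is degenerate elliptic. By Step 3 the bounds are uniform in $i$. Schauder estimates then show that $\pi_i^*w_i\to0$ in $C^\infty$ on a smaller ball. This gives the last sentence of the theorem.

Finally, $\widehat\omega_i\to f^*(\Theta+D)$ locally smoothly by \eqref{eq sigma}. In particular $\widehat\omega_i$ is locally bounded above by a fixed metric on $X$. So the local inverse of $\pi_i$ maps a coordinate ball of fixed radius around $x_i$ into the ball above. By Cauchy's estimates, all its derivatives at $x_i$ are bounded independently of $i$. Hence all derivatives of $w_i$ at $x_i$ tend to zero in fixed coordinates, and the smooth convergence follows. \qed

\section{Lagrangian fibrations}\label{sec lagrangian}

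We now take $f:X\to Y$ as in Theorem~\ref{thm C}, so that $n=2m$ and $k=m$. The smooth fibers are tori and all fibers have pure dimension $m$ \cite{Mat99,Mat00}. We normalize $q$ to be integral. We have $q(\alpha)=0$ and the Fujiki relation $\beta^{2m}=c_Xq(\beta)^m$.

Applying this relation to $\beta+s\alpha$ and comparing the coefficients of $s^m$ gives
\begin{equation}\label{eq fujiki}
\binom{2m}m\,[\omega_Y]^m\,v(\beta)=c_X\big(2q(\alpha,\beta)\big)^m .
\end{equation}
For a K\"ahler class $\beta=a\alpha+t\lambda+w$ we have $q(\alpha,\beta)=t\,q(\alpha,\lambda)$, and therefore
\begin{equation}\label{eq ratio}
\Big(\frac{r(\beta)}{[\omega_Y]^m}\Big)^{1/m}=\frac{q(\beta)}{2q(\alpha,\beta)}=a-|b(\beta)|^2+\frac{t\,q(\lambda)}{2q(\alpha,\lambda)} .
\end{equation}

Polarizing \eqref{eq fujiki} shows that $\int_Fw\lambda^{m-1}=0$ for $w\in W$, and that $\int_Fw^2\lambda^{m-2}=0$ if $m\ge2$. By the Hodge--Riemann relations, $w|_F=0$. So $L(w)$ restricts to zero both on the fibers and on $\ker\sigma(\lambda)$. Now $L(\beta)=t\sigma(\lambda)+L(w)$, and only the term quadratic in $L(w)$ contributes to $f_*L(\beta)^{m+1}$. The formula in the proof of Lemma~\ref{lem finite} gives $\Theta(\beta)=\Theta_{b(\beta)}$, where
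\begin{equation}\label{eq theta b}
\Theta_b=-\frac{m\,q(\alpha,\lambda)}{v(\lambda)}\,f_*\big(L(b)^2\wedge\sigma(\lambda)^{m-1}\big).
\end{equation}
Up to a positive constant, $\Theta_b(\xi,\bar\xi)$ is the squared norm of the constant $(0,1)$-form $\iota_\xi L(b)|_F$ with respect to $\sigma(\lambda)|_F$.

\begin{proposition}\label{prop ball}
The cluster values of $b(\beta)$ as $\beta\to\alpha$ form the closed unit ball of $W_0$.
\end{proposition}

\begin{proof}
Suppose that $\beta_i=a_i\alpha+t_i\lambda+w_i\to\alpha$ and $b(\beta_i)\to b$. Then $|b|\le1$ by \eqref{eq ratio}. Let $Z$ be a component of a fiber and $g:\widetilde Z\to Z$ a projective resolution. Since $f$ is equidimensional and $Y$ is normal, $f$ is open. So $Z$ is a component of a limit cycle of smooth fibers, and
\[
\int_Z\beta_i\lambda^{m-1}\le\int_F\beta_i\lambda^{m-1}=t_iv(\lambda).
\]
As $g^*\lambda$ is nef and big, intersection with $g^*\lambda^{m-1}$ is positive on every nonzero nef class of $\widetilde Z$. Hence $g^*\beta_i=O(t_i)$, and so $g^*w_i=O(t_i)$. Dividing by $\sqrt{t_i}$ gives $g^*b=0$. Thus $b$ has degree zero on every curve in $Z$, and $b\in W_0$.

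For the converse we may assume that $W\ne0$, so that $b_2(X)\ge5$. We use two results on the K\"ahler cone. First, a class in the positive cone which is positive on all rational curves is K\"ahler \cite{Bou01}. Second, by \cite{AV15,AV17,AV20} there is a constant $N$ such that the K\"ahler cone is a connected component of the complement, in the positive cone, of a family of walls $\delta^\perp$ with $\delta$ an integral $(1,1)$-class and $-N\le q(\delta)<0$.

If a class $\beta$ in the positive cone lies on $\delta^\perp$, then projecting $\alpha$ to the span of $\beta$ and $\delta$ gives
\[
0=q(\alpha)\le\frac{q(\alpha,\beta)^2}{q(\beta)}+\frac{q(\alpha,\delta)^2}{q(\delta)} .
\]
Since $q(\alpha,\delta)$ is an integer, every wall which meets the open subset $\mathcal H=\{Nq(\alpha,\beta)^2<q(\beta)\}$ of the positive cone contains $\alpha$.

Let $b\in W_0$ with $|b|<1$, and consider the segment
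\[
\beta_s=\alpha+t\lambda+s\sqrt{2tq(\alpha,\lambda)}\;b,\qquad0\le s\le1 .
\]
We have $q(\beta_s)\ge2tq(\alpha,\lambda)(1-|b|^2)$, so the segment lies in $\mathcal H$ for small $t$. The class $\beta_0$ is K\"ahler. Suppose that there is a first $s$ for which $\beta_s$ is not. Then $\beta_s$ is nef, and $\beta_s\cdot C=0$ for some rational curve $C$. All walls near $\beta_s$ contain $\alpha$, so $\beta_s-\epsilon\alpha$ is still nef for small $\epsilon>0$. Hence $\alpha\cdot C=0$, which means that $f$ contracts $C$. But then $\beta_s\cdot C=t\lambda\cdot C>0$, a contradiction.

So $\beta_1$ is K\"ahler. It satisfies $b(\beta_1)=b$ and tends to $\alpha$ as $t\to0$. The set of cluster values is closed, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm C}}
Part (1) is Proposition~\ref{prop ball}. In (2) we have $\Theta(\beta_i)\to\Theta_b$. Theorem~\ref{thm A} and \eqref{eq ratio} give
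\begin{equation}\label{eq vol}
\vol(\gamma)=(1-|b|^2)^m[\omega_Y]^m .
\end{equation}
Let $T$ be a weak cluster value of $\omega_{\beta_i}$ on $X$. On $X^\circ$ we have $T=f^*(\Theta_b+D)$ with $\langle D^m\rangle=\vol(\gamma)\nu$.

Let $T_b$ be the extension by zero of $f^*\Theta_b$ from $X^\circ$ to $X$. It is closed and $0\le T_b\le T$. Let $\xi$ be its class. Both $\xi$ and $\alpha-\xi$ are pseudoeffective, so both pair nonnegatively with the nef class $\alpha$. This forces $q(\alpha,\xi)=0$. As $T_b$ charges no divisor, we also have $q(\xi)\ge0$ by \cite[Propositions 3.2 and 4.2]{Bou04}. The form $q$ is Lorentzian on $H^{1,1}(X,\R)$, so $\xi=\varrho\alpha$ with $0\le\varrho\le1$.

On $X'$ we can now write the pullbacks of $T_b$ and $T-T_b$ as $f'^*S_1$ and $f'^*S_2$, for closed positive currents $S_1\in\varrho[\omega_Y]$ and $S_2\in(1-\varrho)[\omega_Y]$ on $Y'$. On $Y^\circ$ we have $S_1=\Theta_b$ and $S_2=D$. The current $S_1-\Theta_b$ is positive and supported on $\Sigma$, and
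\begin{equation}\label{eq gamma}
\gamma=(1-\varrho)[\omega_Y]+[S_1-\Theta_b].
\end{equation}
It follows that
\[
\vol(\gamma)\ge(1-\varrho)^m[\omega_Y]^m\ge\int\langle S_2^m\rangle=\vol(\gamma).
\]
Comparing with \eqref{eq vol} gives $\varrho=|b|^2$. If $|b|=1$, then $S_2=0$. If $|b|<1$, then $S_2=(1-|b|^2)\omega_\can$ by uniqueness for the Monge--Amp\`ere equation. This determines $T$ and proves (2).

Suppose that $|b|<1$. By \eqref{eq gamma}, the ample locus of $\gamma$ contains $Y^\circ$. On $Y^\circ$ we have $D_\gamma=(1-|b|^2)\omega_\can$, which is smooth by \cite{ST12}. Hence (3) follows from Theorem~\ref{thm B}. \qed

\begin{corollary}\label{cor discontinuous}
The map $\beta\mapsto\omega_\beta$ has a weak limit at $\alpha$ if $W_0=0$, and has none if $\dim W_0>2m$. In particular, it has no limit at the fiber class of an elliptic K3 surface with $\sum_y(m_y-1)\le15$, where $m_y$ is the number of components of the fiber over $y$.
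\end{corollary}

\begin{proof}
The first claim is immediate from Theorem~\ref{thm C}. For the second, fix $y\in Y^\circ$ and a nonzero tangent vector $\xi$ at $y$. The real linear map $b\mapsto\iota_\xi L(b)|_{F_y}$ takes values in a space of real dimension $2m$, so it kills some unit vector $b\in W_0$. Then $\Theta_b$ is degenerate at $y$, whereas $\omega_\can$ is not. So $b$ and $0$ give different limits. For an elliptic K3 surface, $\dim W_0=18-\sum_y(m_y-1)$.
\end{proof}

\subsection{Proof of Corollary \ref{cor D}}
If $q(\alpha)>0$, then $\alpha$ is nef and big, and the claim is \cite[Theorem 2.3]{Tos25}.

Suppose that $\R\alpha$ is a rational isotropic line. By \cite{OAI26}, a nef line bundle on a compact K\"ahler manifold with trivial canonical bundle is numerically equivalent to a semiample $\mathbb Q$-line bundle. By \cite{Mat99}, a multiple of $\alpha$ is therefore the class of a Lagrangian fibration. Since $\omega_{c\beta}=c\,\omega_\beta$, Theorem~\ref{thm C} applies.

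It remains to show that if $q(\alpha)=0$ and $\R\alpha$ is irrational, then $\alpha$ contains only one closed positive current. Rigidity results of this type are due to Filip--Tosatti \cite{FT23} and Sibony--Soldatenkov--Verbitsky \cite{SSV23}, and the passage from collapse to rigidity is treated by Fu--Ouyang \cite{FO26}. We include the argument in the form we need.

Take $\lambda$ ample, and put $\widehat\beta_t=(\alpha+t\lambda)/\sqrt{q(\alpha+t\lambda)}$. For each primitive integral isotropic class $\ell$ in the closed positive cone of $N^1(X)_\R$, let $\mathcal H_\ell$ be the set of classes $\beta$ in the positive cone with $q(\beta)=1$ and $q(\beta,\ell)<1/2$. These open sets are pairwise disjoint, since $1\le q(\ell,\ell')\le2q(\beta,\ell)q(\beta,\ell')$ for $\ell\ne\ell'$. For each $\ell$ we have $q(\widehat\beta_t,\ell)\to\infty$ as $t\to0$. By connectedness, there is a sequence $t_j\to0$ such that $\widehat\beta_{t_j}$ lies in no $\mathcal H_\ell$.

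By the cone conjecture for $X$ \cite{MY15,AV17,AV20}, the ample cone is covered by the $\Aut(X)$-translates of a cone spanned by finitely many primitive integral nef classes $g_l$. Let $\beta=\sum x_lg_l$, with $x_l\ge0$, be a translate of $\widehat\beta_{t_j}$. If $q(g_l)>0$, then $x_l^2q(g_l)\le q(\beta)=1$. If $q(g_l)=0$, then $x_l/2\le x_lq(\beta,g_l)\le1$. So these translates form a bounded set, and the metrics $\omega_{\widehat\beta_{t_j}}$ have bounded diameter. After rescaling, the diameter of $\omega_{\alpha+t_j\lambda}$ tends to zero.

Choose smooth forms $\theta_\alpha\in\alpha$ and $\theta_\lambda\in\lambda$ with $\theta_\lambda>0$, and write $\omega_{\alpha+t_j\lambda}=\theta_\alpha+t_j\theta_\lambda+dd^c\vphi_j$. Let $\theta_\alpha+dd^c\vphi$ be any closed positive current in $\alpha$, and normalize all potentials to have mean zero. Then $\vphi-\vphi_j$ is $\omega_{\alpha+t_j\lambda}$-plurisubharmonic. By Lemma~\ref{lem heat}(1),
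\[
\|\vphi-\vphi_j\|_{L^1(\mu)}\le2\sup(\vphi-\vphi_j)\longrightarrow0 .
\]
Hence $\vphi$ is unique. \qed

\end{document}
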